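\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[text={150mm,240mm},centering]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\bC}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\hess}{\mathrm{dd^c}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bd}{\partial\Delta}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

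\title[General type and uniformization by holomorphic discs]{Characterizations of general type and of locally symmetric varieties by holomorphic discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a quasi-compact K\"ahler manifold of dimension $n$ is of log general type if and only if, for some $k$, there are $nk$ algebraically independent polynomials which are bounded on the $k$-jets of holomorphic discs centered at a general point. We also prove that the complete K\"ahler--Einstein volume form at a point is at least that of the convex hull of the Kobayashi indicatrix, and that equality at one point characterizes the quotients of bounded symmetric domains. Both results come from a Schwarz lemma on the space of holomorphic discs. As applications we obtain a hyperbolic counterpart of Mori's bound $n+1$, and a sharp volume estimate for hermitian metrics of negative holomorphic sectional curvature.
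\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
The conjectures of Kobayashi and Lang \cite{Lan86} predict that one can decide whether a variety is of log general type by looking at the holomorphic discs it contains. In practice, hyperbolicity and general type are usually both deduced from an auxiliary structure. In the work of Cadorel--Deng \cite{CD21} this structure is a nilpotent harmonic bundle, which induces a closed $(1,1)$-form of negative holomorphic sectional curvature. Their argument needs the form to be closed, and they leave the hermitian case open. In this paper we use no auxiliary structure and work with the discs themselves.

Let $U$ be a complex manifold of dimension $n$. For $x\in U$, let $J_k(x)\simeq\bC^{nk}$ be the space of $k$-jets of germs $(\bC,0)\to(U,x)$, and set
\[
I_k(x):=\{j_k\gamma\mid \gamma:\Delta\to U\text{ holomorphic},\ \gamma(0)=x\}\subset J_k(x).
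\]
Thus $I_1(x)\subset T_xU$ is the Kobayashi indicatrix. We say that $U$ is \emph{$k$-bounded at $x$} if there are $nk$ algebraically independent polynomials on $J_k(x)$ which are bounded on $I_k(x)$. Our first result shows that this property detects general type.

\begin{thmx}\label{main}
For a quasi-compact K\"ahler manifold $U$, the following are equivalent.
\begin{enumerate}
\item $U$ is of log general type.
\item For some $k$, $U$ is $k$-bounded at every point of a non-empty Zariski open set.
\item For some $k$, $U$ is $k$-bounded at every point of a non-pluripolar set.
\end{enumerate}
When these conditions hold, $U$ is quasi-projective.
\end{thmx}

The main implication is (iii)$\Rightarrow$(i). Nothing is assumed in (iii) about the dependence of the polynomials on $x$, and $U$ may contain rational or entire curves through the points in question.

For $k=1$ the method gives a sharp inequality. Recall that a bounded convex domain $B$ carries a complete K\"ahler--Einstein metric $\omega_B$ \cite{CY80,MY83}. All K\"ahler--Einstein metrics below are normalized by $\hess\log\omega^n=\omega$.

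\begin{thmx}\label{main2}
Let $U$ be a quasi-compact K\"ahler manifold with a complete K\"ahler--Einstein metric $\omega_U$, for instance a projective manifold with ample canonical bundle. Let $x\in U$, and let $B\subset T_xU$ be the open unit ball of a norm, with $I_1(x)\subset\overline B$. Then
\[
\omega_U^n(x)\geq\omega_B^n(0).
\]
Equality holds if and only if $B$ is a bounded symmetric domain and there is a holomorphic covering $(B,0)\to(U,x)$ tangent to the identity.
\end{thmx}

A bounded symmetric domain, in its Harish-Chandra realization, is the interior of its own indicatrix. So its quasi-compact K\"ahler quotients are characterized by the equality of two numbers at a single point. The case where $B$ is a round ball reads as follows.

\begin{corx}\label{cor:mori}
Let $U$ be as in Theorem \ref{main2}. Unless $U$ is a quotient of the unit ball, every point of $U$ is the center of a holomorphic disc $\gamma:\Delta\to U$ with $\omega_U(\gamma'(0))>n+1$.
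\end{corx}

For ball quotients the maximum of $\omega_U(\gamma'(0))$ is exactly $n+1$. This mirrors Mori's bound $n+1$ for the anticanonical degree of rational curves, and the characterization of projective space by the extremal case \cite{CMS02}.

Finally we return to the setting of \cite[Theorem C]{CD21}, without the closedness assumption.

\begin{corx}\label{cor:hermitian}
Let $(Y,D)$ be a compact K\"ahler log pair and $U:=Y-D$. Let $\eta$ be a smooth semipositive $(1,1)$-form on $U$, not necessarily closed. Assume that, on a non-empty Zariski open set, $\eta$ is positive definite with holomorphic sectional curvature at most $-2\pi c<0$. Then $Y$ is projective, $K_Y+D$ is big, and
\[
\vol(K_Y+D)\geq\Big(\frac{(n+1)c}{2}\Big)^n\int_U\eta^n .
\]
If equality holds and $U$ has a complete K\"ahler--Einstein metric, then $U$ is a ball quotient.
\end{corx}

Let us say what is not proved here. Lang's conjecture predicts that $I_1(x)$ itself is bounded at a general point of a variety of log general type. Theorem \ref{main} gives only the weaker property (ii). Nor do we prove, in general, that the manifold in Corollary \ref{cor:hermitian} is pseudo-Picard hyperbolic. For $n=2$ this follows by combining the corollary with the extension theorem of Guo--Hou--Xie \cite[Corollary 22.1]{GHX26}, which answers the hermitian question of \cite[\S1.2]{CD21} for surfaces. We leave it open for $n\geq3$.

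\subsection{Related works}
For K\"ahler metrics of negative holomorphic sectional curvature, positivity of the canonical bundle was established by Wu--Yau \cite{WY16}, Tosatti--Yang \cite{TY17} and Diverio--Trapani \cite{DT19}, and by Guenancia \cite{Gue22} in the logarithmic case. These works rest on Royden's Schwarz lemma \cite{Roy80}, which uses the symmetries of the K\"ahler curvature tensor. When $D=0$ and $\eta$ is K\"ahler, that lemma already gives the inequality of Corollary \ref{cor:hermitian}. The results of \cite{CD21} on harmonic bundles were extended to big Zariski dense representations into semisimple groups in \cite{CDY22}.

More recently, OpenAI \cite{Ope26} proved that a compact hyperbolic K\"ahler manifold has ample canonical bundle. Qin--Tian \cite{QT26} proved, among other things, that pseudo-Kobayashi hyperbolic projective varieties are of general type. These are the closest predecessors of (iii)$\Rightarrow$(i); they concern compact spaces and the case $k=1$. To our knowledge, the idea of extracting positivity of the canonical bundle from the second variation at an extremal disc is due to \cite{Ope26}. Our proofs use no result of these preprints.

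The implication (i)$\Rightarrow$(ii) is a consequence of Demailly's theorem on jet differentials \cite{Dem11,CDDR24} and the logarithmic derivative lemma. Campana--P\u aun \cite{CP19} proved an algebraic converse to Demailly's theorem, whose hypothesis is the existence of global sections. Theorem \ref{main2} resembles the multidimensional Suita inequality of B\l ocki--Zwonek \cite{BZ15}, which bounds the Bergman kernel of a pseudoconvex domain by the volume of its indicatrix. The minimal discs used in the equality case are analogues of Lempert's stationary discs \cite{Lem81}.

Our main tool, Theorem \ref{thm:schwarz}, transplants the Ahlfors--Schwarz lemma for volume forms to the space of discs. There are two obstacles. First, $K_Y+D$ need not be nef, so we cannot start from a smooth solution of the Monge--Amp\`ere equation. We use smooth supersolutions instead, in the spirit of the viscosity method of \cite{EGZ11}. Second, discs in $U$ may bubble off rational curves and converge to discs meeting $D$. We prevent this by penalizing the Green energy of the area measure. This energy blows up under bubbling, yet its complex Hessian is bounded above by a boundary term (Claim \ref{claim:levi}).

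\section*{Notations}
\begin{itemize}
\item A \emph{compact K\"ahler log pair} $(Y,D)$ is a connected compact K\"ahler manifold of dimension $n\geq1$ together with a simple normal crossing divisor. Its complement $U:=Y-D$ is called \emph{quasi-compact K\"ahler}. It is \emph{of log general type} if $K_Y+D$ is big.
\item $\hess:=\frac{i}{2\pi}\partial\bar\partial$. We identify $\alpha=\frac{i}{2\pi}\sum\alpha_{j\bar l}\,dz_j\wedge d\bar z_l$ with the hermitian form $(\alpha_{j\bar l})$, and write $\alpha(v):=\alpha(v,v)$.
\item For a volume form $\mu=e^u(\hess|z|^2)^n$ and a frame $\mathbf e=(e_1,\dots,e_n)$, we put $\mu(\mathbf e):=e^u|\det\mathbf e|^2$. The K\"ahler--Einstein equation is $\det(u_{j\bar l})=e^u$. The unit ball has $\omega_B(\xi)=(n+1)|\xi|^2$ at the origin.
\item As in \cite{CD21}, holomorphic sectional curvature at most $-2\pi c$ means that $\hess\log\eta(\gamma')\geq c\,\gamma^*\eta$ along immersed holomorphic curves.
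\item $\Delta$ is the unit disc, $d\sigma:=\hess|z|^2$, and $\int_{\bd}$ denotes the mean value on the unit circle. A \emph{closed disc} in $U$ is a holomorphic map from a neighborhood of $\overline\Delta$ to $U$.
\end{itemize}

\section{Technical preliminaries}

Throughout the paper we fix a compact K\"ahler log pair $(Y,D)$ and a K\"ahler form $\omega$ on $Y$. We also fix a smooth hermitian metric $\Omega$ on $\det T_Y(-\log D)$, which we view as a volume form on $U$. For a local holomorphic frame $\mathbf e$ of $T_Y(-\log D)$, the form $\theta_0:=\hess\log\Omega(\mathbf e)$ represents $c_1(K_Y+D)$. Given a real number $t\geq0$, we put
\[
\theta:=\theta_0+t\omega,\qquad \theta_\varphi:=\theta+\hess\varphi .
\]
We will take $t=0$ except in the proof of Theorem \ref{main}.

\subsection{Subsolutions and supersolutions}
A real $(1,1)$-form $\alpha$ on $Y$ induces a hermitian form on $T_Y(-\log D)$. Let $\alpha_+^n$ be its determinant where it is semipositive, and $0$ elsewhere. Then $\alpha_+^n$ is continuous and non-decreasing in $\alpha$, and it vanishes along $D$.

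\begin{dfn}
A \emph{supersolution} is a function $\varphi\in C^\infty(Y)$ such that
\begin{equation}\label{eq:super}
(\theta_\varphi)_+^n<e^\varphi\Omega
\end{equation}
everywhere on $Y$. A \emph{subsolution} is an upper semicontinuous function $\varphi:U\to[-\infty,\infty)$ with the following property: if $\chi\geq\varphi$ is smooth near $y\in U$ and $\chi(y)=\varphi(y)$, then $(\theta_\chi)^n_+\geq e^\chi\Omega$ at $y$.
\end{dfn}

Recall that the volume of a pseudo-effective $(1,1)$-class is the supremum of $\int_YT_{\rm ac}^n$ over its closed positive currents $T$. By Boucksom \cite{Bou02}, it is positive if and only if the class is big, and it agrees with the usual volume for line bundles. The next two lemmas are standard; compare \cite[\S1]{EGZ11} and \cite{Yau78}.

\begin{lem}\label{lem:big}
Let $\varphi\not\equiv-\infty$ be a subsolution which is bounded above. Then $\varphi$ extends to a $\theta$-psh function on $Y$, and
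\[
0<\int_Ue^\varphi\Omega\leq\vol\{\theta\}.
\]
In particular, $\{\theta\}$ is big.
\end{lem}

\begin{proof}
All upper test functions satisfy $\theta_\chi\geq0$, so $\varphi$ is $\theta$-psh on $U$. It extends to $Y$ because it is bounded above.

On a closed coordinate ball in $U$, write $\theta=\hess p$, $u=p+\varphi$ and $e^{-p}\Omega=e^g(\hess|z|^2)^n$. The functions $u^\ep(y):=\max_{y'}\big(u(y')-|y-y'|^2/\ep\big)$ are semiconvex and decrease to $u$. On a smaller ball, the maximum is attained at a point $y'$ with $|y-y'|=o(1)$ uniformly, and $u(y')\geq u^\ep(y)$. An upper test function for $u^\ep$ at $y$ translates to one for $u$ at $y'$. Hence, for each constant hermitian metric $H$ of determinant $1$,
\[
\tr_H\hess u^\ep\geq n\,e^{(u^\ep+g-o(1))/n}
\]
almost everywhere, and therefore as distributions, by semiconvexity. Let $\ep\to0$, pass to absolutely continuous parts, and take the infimum over a countable dense set of metrics $H$. We get $(\theta_\varphi)_{\rm ac}^n\geq e^\varphi\Omega$.
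\end{proof}

\begin{lem}\label{lem:yau}
Let $t=0$, and let $W\subset U$ be a domain with a complete K\"ahler--Einstein metric $\omega_W$. Then every subsolution satisfies $e^\varphi\Omega\leq\omega_W^n$ on $W$.
\end{lem}

\begin{proof}
Put $w:=\log(e^\varphi\Omega/\omega_W^n)$. An upper test function $\chi$ for $w$ satisfies $\tr_{\omega_W}\hess\chi\geq n(e^{\chi/n}-1)$ at the point of contact. Let $\rho$ be the distance from a point $y$ with $w(y)>-\infty$, and let $R\geq1$. The function $w+2n\log(R^2-\rho^2)$ attains its maximum on $\{\rho<R\}$. At the maximum point we test with a constant minus $2n\log(R^2-\rho^2)$, using Calabi's support function if the point is in the cut locus. Laplacian comparison gives $(R^2-\rho^2)^2e^{w/n}\leq R^4+CR^3$ there. Hence $e^{w(y)/n}\leq1+C/R$, and we let $R\to\infty$.
\end{proof}

\subsection{Holomorphic discs}
Let $G(z,w):=\log\big|\frac{1-\bar wz}{z-w}\big|^2$ be the Green function of $\Delta$, and put $\cG g(z):=\int G(z,w)g(w)\,d\sigma(w)$. If $f$ is continuous on $\overline\Delta$ and $f_{z\bar z}\in L^2(\Delta)$, then
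\begin{equation}\label{eq:green}
\cG(f_{z\bar z})=Pf-f,
\end{equation}
where $Pf$ is the Poisson integral of $f|_{\bd}$. For a holomorphic map $\gamma:\Delta\to Y$ and a smooth real $(1,1)$-form $\alpha$, define
\[
T_\alpha(\gamma):=\int_\Delta G(0,\cdot)\,\gamma^*\alpha,\qquad
A(\gamma):=\int_\Delta m\,d\sigma,\qquad
\cE(\gamma):=\int_\Delta m\,\cG m\,d\sigma ,
\]
where $m:=\omega(\gamma')$. These are the characteristic, the area and the \emph{Green energy} of $\gamma$. The first integral converges whenever $A(\gamma)<\infty$.

We will use three known facts. They are, in order, \cite[Lemma 4.3.1]{MS12}, a special case of \cite[Theorem 1.2]{For07}, and the classical Wiener--Hopf factorization \cite{CG81}.

\begin{thm}\label{thm:facts}\leavevmode
\begin{enumerate}
\item There are $\ep_0,C>0$ such that every holomorphic map $\gamma:\{|z|<r\}\to Y$ of area $a\leq\ep_0$ satisfies $\omega(\gamma'(0))\leq Ca/r^2$.
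\item If $\gamma:\overline\Delta\to Y$ is continuous, and holomorphic on $\Delta$, then its graph has a Stein open neighborhood in $\bC\times Y$.
\item Let $\mathcal R$ be the H\"older algebra $C^\beta(\bd)$, $0<\beta<1$, or the algebra of absolutely convergent Fourier series. Let $M$ be a positive definite hermitian matrix function with entries in $\mathcal R$. Then $b^*Mb={\rm Id}$ on $\bd$ for a matrix $b$ such that the entries of $b$ and $b^{-1}$ lie in $\mathcal R$ and extend holomorphically to $\Delta$.\qed
\end{enumerate}
\end{thm}

\section{The envelope of the supersolutions}

Large constants are supersolutions. In this section we show that the infimum of all supersolutions is a subsolution, and we attach a hermitian metric to each supersolution.

\begin{lem}\label{lem:glue}
Let $\varphi$ be a supersolution and let $W\subset Y$ be open. Let $\chi$ be smooth near $\overline W$. Assume that $\chi$ satisfies \eqref{eq:super} on $\overline W$ and that $\chi>\varphi$ on $\partial W$. Then for every $\ep>0$ there is a supersolution $\varphi'\leq\varphi$ with $\varphi'\leq\chi+\ep$ on $W$.
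\end{lem}

\begin{proof}
After adding to $\chi$ a constant in $(0,\ep)$, we may assume that $0$ is a regular value of $f:=\chi-\varphi$. Fix a smooth concave function $M$ with $M(s)=\min(s,0)$ for $|s|\geq1$ and $M''<0$ on $(-1,1)$. For small $\tau>0$, set $\varphi':=\varphi+\tau M(f/\tau)$ on $W$ and $\varphi':=\varphi$ elsewhere. Then $\varphi'$ is smooth and $\varphi'\leq\min(\varphi,\chi)$ on $W$.

We only have to check \eqref{eq:super} at points of $U\cap W$ where $|f|<\tau$. There $\varphi'\geq\max(\varphi,\chi)-2\tau$, and
\[
\theta_{\varphi'}=(1-a)\theta_\varphi+a\theta_\chi+\frac{M''(f/\tau)}{\tau}\,\frac{i}{2\pi}\partial f\wedge\bar\partial f,\qquad a:=M'(f/\tau)\in[0,1].
\]
The last term is seminegative. By compactness of $\overline W$, there is $\kappa>0$ such that \eqref{eq:super} holds for $\varphi'$ whenever $\tau<\kappa$ and $a\notin[\kappa,1-\kappa]$. If $a\in[\kappa,1-\kappa]$, then $M''(f/\tau)$ and $|\partial f|_\omega$ are bounded away from $0$. So for small $\tau$ the form $\theta_{\varphi'}$ has a negative direction, and $(\theta_{\varphi'})_+^n=0$.
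\end{proof}

\begin{proposition}\label{prop:envelope}
The infimum $\varphi_\infty$ of all supersolutions is a subsolution, possibly identically $-\infty$. Moreover, there are supersolutions $\varphi_j$ and continuous functions $g_j$ decreasing to $\varphi_\infty$ such that $\varphi_\infty\leq\varphi_j\leq g_j$.
\end{proposition}

\begin{proof}
By the Lindel\"of property, $\varphi_\infty$ is the infimum of a sequence of supersolutions. Let $g_j$ be the minimum of the first $j$ of them, plus $1/j$. Lemma \ref{lem:glue} with $W=Y$ provides $\varphi_j$.

Suppose that $\chi$ is an upper test function for $\varphi_\infty$ at $y\in U$ which satisfies \eqref{eq:super} at $y$. Take coordinates centered at $y$. For small $\ep,r>0$, the function $\chi':=\chi+\ep|z|^2-\ep r^2/2$ satisfies \eqref{eq:super} on $\{|z|\leq r\}$. On the sphere $\{|z|=r\}$ we have $\chi'>\varphi_\infty$, hence $\chi'>\varphi_j$ for large $j$ by compactness. Lemma \ref{lem:glue} now yields a supersolution whose value at $y$ is at most $\varphi_\infty(y)-\ep r^2/4$. This is absurd.
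\end{proof}

\begin{lem}\label{lem:metric}
For every supersolution $\varphi$ there is a smooth hermitian metric $h$ on $T_Y(-\log D)$ with $\det h=e^\varphi\Omega$ and $\tr_h\theta_\varphi\leq n$.
\end{lem}

\begin{proof}
At a given point, add a small positive definite form to the positive part of $\theta_\varphi$. The result $h$ satisfies $\det h<e^\varphi\Omega$ and $\tr_h\theta_\varphi<n$. These conditions are open, and they are convex in the dual metric $h^{-1}$. A partition of unity therefore gives a global metric satisfying both. Multiply it by a function $\geq1$ to obtain $\det h=e^\varphi\Omega$.
\end{proof}

\section{A Schwarz lemma on the space of discs}

Fix $x\in U$ and coordinates $(z_1,\dots,z_n)$ centered at $x$. The Taylor coefficients identify $J_k(x)$ with $(\bC^n)^k$. Changes of coordinates act on them by polynomial automorphisms, so polynomials on $J_k(x)$ are intrinsically defined.

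\begin{dfn}
An upper semicontinuous function $\Phi$ from a neighborhood of $I_k(x)$ to $[-\infty,\infty)$ is \emph{admissible} if
\begin{itemize}
\item $\Phi$ is bounded above on $I_k(x)$;
\item near each point of $I_k(x)$ where it is finite, $\Phi$ is smooth, and its Levi form at that point is positive with determinant at least $e^\Phi$.
\end{itemize}
\end{dfn}

Put $c_x:=\log\Omega(\partial_{z_1},\dots,\partial_{z_n})(x)$. For a closed disc $\gamma$ centered at $x$ and an upper semicontinuous function $\varphi$, set
\[
S_\varphi(\gamma):=c_x+T_\theta(\gamma)+\int_{\bd}\varphi\circ\gamma .
\]

\begin{thm}\label{thm:schwarz}
Assume that there is a $\theta$-psh function $\psi$ on $Y$ with $\psi(x)>-\infty$. Then for every admissible $\Phi$ and every closed disc $\gamma$ in $U$ centered at $x$,
\[
\Phi(j_k\gamma)\leq k\,S_{\varphi_\infty}(\gamma)+nk\log k .
\]
\end{thm}

\begin{proof}
By Proposition \ref{prop:envelope} and monotone convergence, it suffices to prove the inequality with a supersolution $\varphi$ in place of $\varphi_\infty$. Let $h$ be the metric given by Lemma \ref{lem:metric}.

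Let $\cD$ be the set of holomorphic maps $\gamma:\Delta\to U$ with $\gamma(0)=x$ and $A(\gamma)+\cE(\gamma)<\infty$. By Jensen's formula, the expression
\[
S(\gamma):=c_x+\varphi(x)+T_{\theta_\varphi}(\gamma)
\]
extends $S_\varphi$ to $\cD$. For closed discs we have $S_\psi\geq c_x+\psi(x)$, and $\psi-\varphi$ is bounded above. So $S$ is bounded below on closed discs, and hence on $\cD$, by dilation. Therefore
\[
F(\gamma):=\Phi(j_k\gamma)-kS(\gamma)
\]
is bounded above on $\cD$. Let $M$ be its supremum, which we may assume to be finite. We must show that $M\leq nk\log k$. For $\delta>0$, consider
\[
F_\delta:=F-\delta(A+\cE).
\]

\begin{claim}\label{claim:exist}
$F_\delta$ attains its maximum at some $\gamma_\delta\in\cD$. As $\delta\to0$, we have $F(\gamma_\delta)\to M$ and $\delta A(\gamma_\delta)\to0$.
\end{claim}

\begin{proof}
Along a maximizing sequence, $A$ and $\cE$ are bounded. Since $G$ is positive and tends to infinity along the diagonal, the bound on $\cE$ shows that small discs contained in a compact subset of $\Delta$ have uniformly small area. By Theorem \ref{thm:facts}(i), a subsequence converges locally uniformly to a holomorphic map $\gamma_\delta:\Delta\to Y$. As $\gamma_\delta(0)=x\notin D$, Hurwitz's theorem gives $\gamma_\delta(\Delta)\subset U$.

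The functionals $A$ and $\cE$ are lower semicontinuous by Fatou's lemma, and $\Phi$ is upper semicontinuous. The values of $S$ converge, because the annulus $\{|z|>r\}$ contributes $O(A\log(1/r))$. So $\gamma_\delta$ is a maximizer. Finally $\liminf_{\delta\to0}F_\delta(\gamma_\delta)\geq F(\gamma)$ for each $\gamma\in\cD$, while $F\leq M$. This gives the second assertion.
\end{proof}

We now fix $\delta$ and write $\gamma:=\gamma_\delta$ and $m:=\omega(\gamma')$.

\begin{claim}\label{claim:lip}
$\gamma$ extends to a Lipschitz map $\overline\Delta\to Y$.
\end{claim}

\begin{proof}
In this proof the constants may depend on $\gamma$ and $\delta$. Let $\zeta\in\bd$, let $\ell>0$ be small, and put $\Delta':=\{z\in\Delta\mid|z-\zeta|>\ell\}$. Let $\rho:\Delta\to\Delta'$ be the conformal map with $\rho(0)=0$ and $\rho'(0)>0$. Let $G'\leq G$ be the Green function of $\Delta'$, extended by zero, and put $w:=G(0,\cdot)-G'(0,\cdot)$.

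For $|z|\geq1/2$ we have $G(0,z)\leq4(1-|z|^2)$. The maximum principle then gives $w\leq4\ell^2(1-|z|^2)/|z-\zeta|^2$ on $\Delta'$. Hence
\[
0\leq w(z)\leq\frac{8\ell^2}{\max(\ell,|z-\zeta|)}\quad\text{on }\Delta .
\]
In particular $1-\rho'(0)^2\leq w(0)=O(\ell^2)$. The function $\rho(z)/z$ is bounded by $1$, so its non-constant Taylor coefficients have modulus at most $1-\rho'(0)^2$. Thus $j_k(\gamma\circ\rho)=j_k\gamma+O(\ell^2)$. Moreover, $\cE(\gamma\circ\rho)\leq\cE(\gamma)$ and
\[
A(\gamma)-A(\gamma\circ\rho)=\int_{\Delta-\Delta'}m\,d\sigma,\qquad
|S(\gamma)-S(\gamma\circ\rho)|\leq C\int_\Delta w\,m\,d\sigma .
\]
Set $N(\ell):=\sup_{\zeta}\int_{\Delta\cap\{|z-\zeta|\leq\ell\}}m\,d\sigma$. Since $\Phi$ is smooth near $j_k\gamma$, the inequality $F_\delta(\gamma\circ\rho)\leq F_\delta(\gamma)$ yields
\[
N(\ell)\leq C\ell^2\Big(1+\int_\ell^\infty\frac{N(r)}{r^2}\,dr\Big).
\]
Starting from $N\leq A(\gamma)$, we obtain successively $N=O(\ell)$, $N=O(\ell^2\log(1/\ell))$ and $N=O(\ell^2)$. Theorem \ref{thm:facts}(i), applied to the disc of center $z$ and radius $1-|z|$, now shows that $m$ is bounded.
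\end{proof}

The boundary of $\gamma$ may meet $D$. We therefore deform $\gamma$ along logarithmic vector fields.

\begin{claim}\label{claim:frame}
The bundle $\gamma^*T_Y(-\log D)$ has a frame $\mathbf e=(e_1,\dots,e_n)$ which is continuous on $\overline\Delta$, holomorphic on $\Delta$, and $h$-orthonormal on $\bd$. For each $v=z^le_i$ with $l\geq1$, there is a holomorphic family $\gamma_s\in\cD$, defined for small $s\in\bC$, with $\gamma_0=\gamma$ and $\partial_s\gamma_s|_{s=0}=v$. Along this family $S$, $A$ and $\cE$ are of class $C^2$, and may be differentiated under the integral sign.
\end{claim}

\begin{proof}
Take a Stein neighborhood of the graph of $\gamma$, by Theorem \ref{thm:facts}(ii). On it, the pull-back of $T_Y(-\log D)$ is generated by finitely many sections $\xi_1,\dots,\xi_N$, and the resulting surjection from the trivial bundle splits. Thus $\gamma^*T_Y(-\log D)$ is the image of an idempotent matrix $p(z)$ with entries in the disc algebra. The idempotents $p(rz)$, $0\leq r\leq1$, form a continuous path, so $p$ is conjugate to the constant $p(0)$. Hence the bundle has a frame whose members are combinations of the $\xi_\nu(z,\gamma(z))$ with coefficients in the disc algebra. By approximation we may take these coefficients to be polynomials.

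By Claim \ref{claim:lip}, the Gram matrix of this frame is Lipschitz on $\bd$. Theorem \ref{thm:facts}(iii) with $\beta=7/8$ then gives $\mathbf e$. We can write $v=\sum_\nu a_\nu(z)\xi_\nu(z,\gamma(z))$, where $a=(a_\nu)$ is holomorphic and bounded, $a(0)=0$, and $|a'(z)|\leq C(1-|z|)^{-1/8}$.

Let $\Xi(z,y,w)$ be the image of $y$ under the composition of the flows of $\xi_\nu(z,\cdot)$ for the times $w_\nu$. It is holomorphic for $(z,y)$ near the graph and $w\in\bC^N$ small. The fields are tangent to $D$, so $\Xi(z,y,w)\in U$ whenever $y\in U$. Put
\[
\gamma_s(z):=\Xi(z,\gamma(z),s\,a(z)).
\]
For any smooth $(1,1)$-form $\alpha$ on $Y$, the function $\alpha(\gamma_s')$ and its derivatives in $s,\bar s$ of order at most two are bounded by $C(1+|a'|^2)$. This bound lies in $L^2(\Delta)$, and the claim follows by dominated convergence.
\end{proof}

For a functional $Q$ on $\cD$, write $L_vQ:=\partial_s\partial_{\bar s}Q(\gamma_s)|_{s=0}$.

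\begin{claim}\label{claim:levi}
There is a constant $C$, independent of $\delta$, such that for $1\leq l\leq k$,
\[
\sum_{i=1}^nL_{z^le_i}S\leq n,\qquad
\sum_{i=1}^nL_{z^le_i}(A+\cE)\leq C\,(1+A(\gamma)).
\]
\end{claim}

\begin{proof}
If $\alpha$ is a closed real $(1,1)$-form, then its pull-back by $(z,s)\mapsto\gamma_s(z)$ is closed. At $s=0$ this gives
\[
\partial_s\,\alpha(\gamma_s')=\partial_z\,\alpha(v,\gamma'),\qquad
\partial_s\partial_{\bar s}\,\alpha(\gamma_s')=\partial_z\partial_{\bar z}\,\alpha(v).
\]
These functions lie in $L^2(\Delta)$ by the previous proof.

\smallskip
\emph{The functional $S$.} Since $v(0)=0$, formula \eqref{eq:green} gives $L_vS=\int_{\bd}\theta_\varphi(v)$. The sum over $i$ is $\int_{\bd}(\tr_h\theta_\varphi)\circ\gamma$, which is at most $n$.

\smallskip
\emph{The Green energy.} Put $f:=\omega(v)$, $b:=\omega(v,\gamma')$ and $w:=\cG(b_z)\in W^{1,2}_0(\Delta)$. Then
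\[
\tfrac12L_v\cE=\int m\,\cG(f_{z\bar z})\,d\sigma+\int b_z\,\overline w\,d\sigma .
\]
By \eqref{eq:green}, the first term is $\int m\,(Pf-f)\,d\sigma$. Since $w_{z\bar z}=-b_z$, integration by parts shows that the second term equals both $\int|w_{\bar z}|^2d\sigma$ and $-\int b\,\overline{w_{\bar z}}\,d\sigma$. By the Cauchy--Schwarz inequality, it is at most
\[
\int|b|^2d\sigma\leq\int mf\,d\sigma .
\]
The interior values of $f$ therefore cancel, and
\[
L_v\cE\leq2\int m\,Pf\,d\sigma\leq2A(\gamma)\max_{\bd}f\leq2A(\gamma)\max_Y\tr_h\omega .
\]

\smallskip
\emph{The area.} Put $\tau:=\tr_h\omega\in C^\infty(Y)$ and $u:=\cG m$. Let $\lambda$ be a non-zero linear combination, with constant coefficients, of the frame dual to $\mathbf e$. The curvature of $h$ is bounded on $Y$, so $\hess\log|\lambda|_h^2\geq-C\gamma^*\omega$. Thus $\log|\lambda|^2_h-Cu$ is subharmonic, and the maximum principle gives
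\[
|\lambda|_h^2\leq e^{Cu}\sum_i|\lambda(e_i)|^2 .
\]
Every covector at a point of $\Delta$ is the value of such a combination. Writing $\omega$ as a sum of squared moduli of covectors, we get $\sum_i\omega(e_i)\geq e^{-Cu}\,\tau\circ\gamma$. Hence, with $\tilde f:=\sum_i\omega(z^le_i)$ and $C'$ large, the function
\[
g:=\tilde f-\tau\circ\gamma+C'(u+1-|z|^2)
\]
is non-negative on $\overline\Delta$. It vanishes on $\bd$ and has integrable Laplacian. Considering the derivative of its circular means as the radius tends to $1$, we find $\int_\Delta\hess g\leq0$. Therefore
\[
\sum_iL_{z^le_i}A=\int_\Delta\hess\tilde f\leq\int_\Delta\gamma^*\hess\tau+C'(A(\gamma)+1)\leq C''(1+A(\gamma)).
\]
All the constants depend only on $h$, $\omega$ and $k$.
\end{proof}

We can now conclude. The function $\log(e^\varphi\Omega)(\mathbf e)$ vanishes on $\bd$, because $\det h=e^\varphi\Omega$. Its $\hess$ is $\gamma^*(\theta_0+\hess\varphi)\leq\gamma^*\theta_\varphi$. So \eqref{eq:green} gives
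\[
|\det\mathbf e(0)|^2\geq e^{-S(\gamma)} .
\]
The $k$-jets of the $nk$ sections $z^le_i$, $1\leq l\leq k$, form a block triangular matrix whose diagonal blocks all equal $\mathbf e(0)$. By admissibility and the inequality of arithmetic and geometric means,
\[
\sum_{l,i}L_{z^le_i}(\Phi\circ j_k)\geq nk\big(e^{\Phi(j_k\gamma)}|\det\mathbf e(0)|^{2k}\big)^{1/nk}\geq nk\,e^{F(\gamma)/nk}.
\]
On the other hand, $L_vF_\delta\leq0$ at the maximizer. Claim \ref{claim:levi} then gives
\[
nk\,e^{F(\gamma_\delta)/nk}\leq nk^2+Ck\,\delta\,(1+A(\gamma_\delta)).
\]
Letting $\delta\to0$ and using Claim \ref{claim:exist}, we obtain $M\leq nk\log k$.
\end{proof}

\section{Proof of Theorem \ref{main}}

If $K_Y+D$ is big, then $Y$ is K\"ahler and Moishezon, hence projective. The implication (ii)$\Rightarrow$(iii) is clear.

\begin{proof}[Proof of \textup{(iii)$\Rightarrow$(i)}]
Suppose that $K_Y+D$ is not big. Let $t\geq0$ be the smallest number for which $\{\theta\}=c_1(K_Y+D)+t\{\omega\}$ is pseudo-effective. Then $\{\theta\}$ is not big. Choose a $\theta$-psh function $\psi\not\equiv-\infty$. By (iii), $U$ is $k$-bounded at some point $x$ with $\psi(x)>-\infty$.

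Let $P=(P_1,\dots,P_{nk})$ be algebraically independent polynomials with $|P|<1$ on $I_k(x)$, and let $J\not\equiv0$ be their Jacobian determinant. The function $1/J$ is algebraic over $\bC(P)$. So there is a non-zero polynomial $q$ such that $q(P)/J$ is integral over $\bC[P]$. It follows that $|q(P)|\leq C|J|$ on $\{|P|<1\}$. Put
\[
\Phi:=\log|q(P)|^2+|P|^2-C' .
\]
Where $\Phi$ is finite, its Levi form is that of $|P|^2$ and has determinant $|J|^2$. Hence $\Phi$ is admissible if $C'$ is large.

The jets of small polynomial discs fill a neighborhood of $0$ in $J_k(x)$. So some closed disc $\gamma$ has $\Phi(j_k\gamma)>-\infty$. Theorem \ref{thm:schwarz} shows that $\varphi_\infty$ is not identically $-\infty$ on $\gamma(\bd)\subset U$. By Proposition \ref{prop:envelope} and Lemma \ref{lem:big}, the class $\{\theta\}$ is big. This is a contradiction.
\end{proof}

For the remaining implication we quote two results. The first is due to Demailly \cite{Dem11}; see \cite[Theorem 1.7]{CDDR24} for the logarithmic case. The second is Hiong's form of the logarithmic derivative lemma \cite[Lemma 4.3]{Yan93}.

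\begin{thm}\label{thm:demailly}
If $Y$ is projective and $K_Y+D$ is big, then for $k\gg0$ the tautological sheaf $\mathcal O(1)$ on the Green--Griffiths bundle of logarithmic $k$-jets of $(Y,D)$ is big.\qed
\end{thm}

\begin{lem}\label{lem:hiong}
Let $g$ be meromorphic on $\Delta$ with $g(0)\neq0,\infty$. For $l\geq1$ and $\frac12\leq r<R<1$,
\[
m\Big(r,\frac{g^{(l)}}{g}\Big)\leq C_l\Big(1+\log^+T(R,g)+\log\frac1{R-r}+\log^+\log^+\frac1{|g(0)|}\Big),
\]
where $m$ and $T$ are Nevanlinna's proximity and characteristic functions, and $C_l$ depends only on $l$.\qed
\end{lem}

\begin{proof}[Proof of \textup{(i)$\Rightarrow$(ii)}]
We may take for $\omega$ the curvature of a metric on an ample line bundle $L$. By Theorem \ref{thm:demailly}, there are $k$ and $d>0$ such that the global logarithmic $k$-jet differentials of weight $d$ with values in $L^{-1}$ define a generically finite rational map on the Green--Griffiths bundle. At a general point $x\in U$ they restrict to weighted homogeneous polynomials on $J_k(x)$, whose ratios generate a field of transcendence degree $nk-1$. So $nk$ of these polynomials are algebraically independent. It remains to show that each such differential $P$ is bounded on $I_k(x)$.

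Choose finitely many rational functions $g_\nu$ on $Y$ such that, near each point, $n$ of the forms $d\log g_\nu$ are a frame of $\Omega^1_Y(\log D)$. Locally, $P$ is a polynomial in the derivatives of the $\log g_\nu$ with holomorphic coefficients. By compactness, every $\gamma:\Delta\to U$ with general center satisfies
\[
\log^+|P(j_k\gamma)|\leq C+C\sum_{\nu}\sum_{l\leq k}\log^+\Big|\frac{(g_\nu\circ\gamma)^{(l)}}{g_\nu\circ\gamma}\Big|\quad\text{on }\Delta .
\]
Write each $g_\nu$ as a quotient of two sections of a power of $L$, and assume that none of these sections vanishes at $x=\gamma(0)$. Put $T(r):=T_\omega(\gamma(r\,\cdot))$. The first main theorem gives $T(r,g_\nu\circ\gamma)\leq C(1+T(r))$. From now on, the constants depend on $x$ but not on $\gamma$.

Assume that $|P(j_k\gamma)(0)|\geq1$. Since $P(j_k\gamma)$ is a holomorphic section of $\gamma^*L^{-1}$, Jensen's formula and Lemma \ref{lem:hiong} give
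\begin{equation}\label{eq:lld}
\log|P(j_k\gamma)(0)|^2+T(r)\leq C\Big(1+\log^+T(R)+\log\frac1{R-r}\Big)
\end{equation}
for $\frac12\leq r<R<1$. In particular $T(r)\leq\frac12T(R)+C'\big(1+\log\frac1{R-r}\big)$. Iterating along the radii $\frac78-2^{-j-3}$, $j\geq0$, we find that $T(\frac34)$ is bounded independently of $\gamma$. Then \eqref{eq:lld} with $r=\frac12$ and $R=\frac34$ bounds $|P(j_k\gamma)(0)|$.
\end{proof}

\section{K\"ahler--Einstein volume and uniformization}

In this section $t=0$ and $k=1$. Let $B\subset T_xU=\bC^n$ be the unit ball of a norm with $I_1(x)\subset\overline B$. Write $\omega_B^n=e^{u_B}(\hess|\xi|^2)^n$. For $0<\lambda<1$, the function $u_B(\lambda\xi)+2n\log\lambda$ is admissible. If some $\theta_0$-psh function is finite at $x$, we may apply Theorem \ref{thm:schwarz} and let $\lambda\to1$. This gives
\begin{equation}\label{eq:basic}
u_B(\gamma'(0))\leq S_{\varphi_\infty}(\gamma)
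\end{equation}
for every closed disc $\gamma$ centered at $x$. For the constant disc it reads
\begin{equation}\label{eq:point}
\omega_B^n(0)\leq(e^{\varphi_\infty}\Omega)(x).
\end{equation}

The equality case rests on the following local statement.

\begin{proposition}\label{prop:rigid}
Let $u$ and $u_B$ be real analytic, strictly psh solutions of the K\"ahler--Einstein equation near $0\in\bC^n$, with $u(0)=u_B(0)$. Assume that
\begin{equation}\label{eq:local}
u_B(\gamma'(0))\leq\int_{\bd}u\circ\gamma
\end{equation}
for all closed discs $\gamma$ centered at $0$ in some neighborhood of $0$. Then there is a germ of holomorphic map $f:(\bC^n,0)\to(\bC^n,0)$ with $df_0={\rm Id}$ and $f^*\hess u=\hess u_B$.
\end{proposition}

\begin{proof}
Let $\cA$ be the Banach algebra of absolutely convergent power series on $\overline\Delta$. The functional $S(\gamma):=\int_{\bd}u\circ\gamma$ is real analytic near $0$ in $(z\cA)^n$, and \eqref{eq:local} holds there by dilation. The Hessian of $S$ at $0$ is $b\mapsto2\int_{\bd}(\hess u)_0(b)$, because the holomorphic quadratic terms have mean zero. So on a small ball of $(z\cA)^n$, the Hessian is bounded below by a positive multiple of $\|b\|^2_{L^2(\bd)}$.

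\smallskip
\emph{Step 1: minimal discs.} A disc is critical for $S$ among the discs with the same derivative at $0$ if and only if the Fourier coefficients of index $\geq2$ of all the functions $u_{\bar l}\circ\gamma$ vanish. The derivative of this condition at $\gamma=0$, in a direction $b\in(z^2\cA)^n$, is $\big(\sum_ju_{j\bar l}(0)b_j\big)_l$. This is an automorphism of $(z^2\cA)^n$. The implicit function theorem gives a real analytic family of critical discs $\gamma_\xi$, for small $\xi\in\bC^n$, with $\gamma_0=0$ and $\gamma_\xi'(0)=\xi$.

Put $V(\xi):=S(\gamma_\xi)$. By convexity, there is $\kappa>0$ such that
\begin{equation}\label{eq:convex}
S(\gamma)\geq V(\xi)+\kappa\|\gamma-\gamma_\xi\|_{L^2}^2\quad\text{for small }\gamma\text{ with }\gamma'(0)=\xi .
\end{equation}
By hypothesis $V\geq u_B$ and $V(0)=u_B(0)$. In particular, $V$ is strictly psh near $0$.

\smallskip
\emph{Step 2: $V=u_B$ near $0$.} Fix a small $\xi$. By Theorem \ref{thm:facts}(iii), there is $\mathbf e\in{\rm GL}_n(\cA)$ whose columns are orthonormal for $\hess u$ along $\gamma_\xi|_{\bd}$. Since $\det(u_{j\bar l})=e^u$, we have
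\[
\log|\det\mathbf e(0)|^2=\int_{\bd}\log|\det\mathbf e|^2=-V(\xi).
\]
For $a\in\bC^n$, consider
\[
q(s):=S(\gamma_\xi+s\,z\,\mathbf e\,a)-V(\xi+s\,\mathbf e(0)a).
\]
By \eqref{eq:convex}, $q\geq0=q(0)$. Hence
\begin{equation}\label{eq:levi}
0\leq q_{s\bar s}(0)=|a|^2-(\hess V)_\xi(\mathbf e(0)a).
\end{equation}
Taking determinants gives $\det(V_{j\bar l})\leq e^V$. Subtract the logarithm of the equation for $u_B$. We find that $w:=V-u_B$ satisfies $\sum a^{j\bar l}w_{j\bar l}\leq w$ for a smooth positive definite matrix $(a^{j\bar l})$. Since $w\geq0=w(0)$, the strong maximum principle gives $w=0$ near $0$.

\smallskip
\emph{Step 3: the isometry.} Now $\det(V_{j\bar l})=e^V$, so equality holds in \eqref{eq:levi} for every $a$. The Hessian of $q$ at $0$ is semipositive with trace zero, and therefore $q(s)=O(|s|^3)$. By \eqref{eq:convex},
\[
\|\gamma_{\xi+s\mathbf e(0)a}-\gamma_\xi-s\,z\,\mathbf e\,a\|_{L^2}=O(|s|^{3/2}).
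\]
Thus the differential of $\xi\mapsto\gamma_\xi$ is the complex linear map $z\,\mathbf e(z)\mathbf e(0)^{-1}$. It follows that $f(\xi):=\gamma_\xi(1)$ is holomorphic, with $df_\xi=\mathbf e(1)\mathbf e(0)^{-1}$. The frame $\mathbf e(0)$ is orthonormal for $\hess V=\hess u_B$ at $\xi$, and $\mathbf e(1)$ is orthonormal for $\hess u$ at $f(\xi)$. So $f$ is an isometry. For $\xi=0$ we may take $\mathbf e$ constant, whence $df_0={\rm Id}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The function $\psi:=\log(\omega_U^n/\Omega)$ is a smooth subsolution. Apply Lemma \ref{lem:yau} to the Poincar\'e metrics of the charts $(\Delta^*)^\ell\times\Delta^{n-\ell}$. It shows that $\psi$ is bounded above. By Lemma \ref{lem:big}, $\psi$ extends to a $\theta_0$-psh function on $Y$, and
\begin{equation}\label{eq:total}
\int_U\omega_U^n\leq\vol(K_Y+D).
\end{equation}
As $\psi$ is finite on $U$, the inequalities \eqref{eq:basic} and \eqref{eq:point} hold at $x$. Lemma \ref{lem:yau} with $W=U$ gives $\varphi_\infty\leq\psi$. Hence $\omega_B^n(0)\leq\omega_U^n(x)$.

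A holomorphic covering $B\to U$ is an isometry, by uniqueness of complete K\"ahler--Einstein metrics. So a covering tangent to the identity gives equality.

Conversely, assume that equality holds. Write $\omega_U^n=e^u(\hess|z|^2)^n$ near $x$. For a closed disc in this chart we have $S_\psi(\gamma)=\int_{\bd}u\circ\gamma$, so \eqref{eq:basic} implies \eqref{eq:local}. Proposition \ref{prop:rigid} provides a germ of holomorphic isometry $f:(B,0)\to(U,x)$ tangent to the identity. Both metrics are complete and real analytic, and $B$ is simply connected. Hence $f$ extends to a Riemannian covering $B\to U$ \cite[Chapter VI, \S6]{KN63}. This covering is holomorphic by analytic continuation.

It remains to see that $B$ is symmetric. By Kaup--Upmeier \cite{KU76}, the orbit of $0$ under $\Aut(B)$ is $B\cap E$ for a complex linear subspace $E$. Put
\[
p(\xi):=\sup\{|g(\xi)|\mid g\in\mathcal O(B),\ |g|\leq1,\ g|_{B\cap E}=0\}.
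\]
This function is continuous, bounded, psh and $\Aut(B)$-invariant. It descends to $U$ and extends to a psh function on $Y$, so it is constant. As $p(0)=0$, every linear form vanishing on $E$ is zero. Thus $B$ is homogeneous. Since $-{\rm Id}$ is a symmetry at $0$, the domain $B$ is symmetric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mori}]
Suppose that $\omega_U(\gamma'(0))\leq n+1$ for all discs centered at some point $x$. Then the round ball $B:=\{\xi\in T_xU\mid\omega_U(\xi)<n+1\}$ satisfies $I_1(x)\subset\overline B$ and $\omega_B(0)=\omega_U(x)$. By Theorem \ref{main2}, it covers $U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hermitian}]
Let $x$ lie in the given Zariski open set, and let $\gamma:\Delta\to U$ be centered at $x$. The preimage of that open set is dense in $\Delta$. So by continuity, $\hess\log\eta(\gamma')\geq c\,\gamma^*\eta$ wherever $\eta(\gamma')>0$. The Ahlfors--Schwarz lemma gives $c\,\eta(\gamma'(0))\leq2$. Thus $I_1(x)$ lies in the closure of the round ball $B_x:=\{\xi\mid c\,\eta(\xi)<2\}$. In particular, $U$ is $1$-bounded at $x$. By Theorem \ref{main}, $K_Y+D$ is big and $Y$ is projective.

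There is now a $\theta_0$-psh function which is finite almost everywhere. So \eqref{eq:point} gives
\[
\Big(\frac{(n+1)c}{2}\Big)^n\eta^n(x)=\omega_{B_x}^n(0)\leq(e^{\varphi_\infty}\Omega)(x)
\]
for almost every $x$. Integrating and applying Lemma \ref{lem:big} proves the volume estimate.

Finally, suppose that $U$ has a complete K\"ahler--Einstein metric. Then $\omega^n_{B_x}(0)\leq\omega_U^n(x)$ by Theorem \ref{main2}. If the volume estimate is an equality, \eqref{eq:total} forces $\omega^n_{B_x}(0)=\omega_U^n(x)$ at some point $x$. Theorem \ref{main2} then shows that the ball $B_x$ covers $U$.
\end{proof}

\begin{thebibliography}{CDDR24}

\bibitem[BZ15]{BZ15}
\textsc{Z.~B\l ocki and W.~Zwonek}. Estimates for the Bergman kernel and the multidimensional Suita conjecture. \emph{New York J. Math.} \textbf{21} (2015), 151--161.

\bibitem[Bou02]{Bou02}
\textsc{S.~Boucksom}. On the volume of a line bundle. \emph{Internat. J. Math.} \textbf{13} (2002), 1043--1063.

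\bibitem[CD21]{CD21}
\textsc{B.~Cadorel and Y.~Deng}. Picard hyperbolicity of manifolds admitting nilpotent harmonic bundles. arXiv preprint, July 2021.

\bibitem[CDY22]{CDY22}
\textsc{B.~Cadorel, Y.~Deng and K.~Yamanoi}. Hyperbolicity and fundamental groups of complex quasi-projective varieties. arXiv:2212.12225.

\bibitem[CDDR24]{CDDR24}
\textsc{F.~Campana, L.~Darondeau, J.-P.~Demailly and E.~Rousseau}. On the existence of logarithmic and orbifold jet differentials. \emph{Ann. H. Lebesgue} \textbf{7} (2024), 1--67.

\bibitem[CP19]{CP19}
\textsc{F.~Campana and M.~P\u aun}. Foliations with positive slopes and birational stability of orbifold cotangent bundles. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{129} (2019), 1--49.

\bibitem[CY80]{CY80}
\textsc{S.-Y.~Cheng and S.-T.~Yau}. On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation. \emph{Comm. Pure Appl. Math.} \textbf{33} (1980), 507--544.

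\bibitem[CMS02]{CMS02}
\textsc{K.~Cho, Y.~Miyaoka and N.~I.~Shepherd-Barron}. Characterizations of projective space and applications to complex symplectic manifolds. \emph{Adv. Stud. Pure Math.} \textbf{35} (2002), 1--88.

\bibitem[CG81]{CG81}
\textsc{K.~Clancey and I.~Gohberg}. \emph{Factorization of matrix functions and singular integral operators}. Birkh\"auser, 1981.

\bibitem[Dem11]{Dem11}
\textsc{J.-P.~Demailly}. Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture. \emph{Pure Appl. Math. Q.} \textbf{7} (2011), 1165--1207.

\bibitem[DT19]{DT19}
\textsc{S.~Diverio and S.~Trapani}. Quasi-negative holomorphic sectional curvature and positivity of the canonical bundle. \emph{J. Differential Geom.} \textbf{111} (2019), 303--314.

\bibitem[EGZ11]{EGZ11}
\textsc{P.~Eyssidieux, V.~Guedj and A.~Zeriahi}. Viscosity solutions to degenerate complex Monge--Amp\`ere equations. \emph{Comm. Pure Appl. Math.} \textbf{64} (2011), 1059--1094.

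\bibitem[For07]{For07}
\textsc{F.~Forstneri\v c}. Manifolds of holomorphic mappings from strongly pseudoconvex domains. \emph{Asian J. Math.} \textbf{11} (2007), 113--126.

\bibitem[Gue22]{Gue22}
\textsc{H.~Guenancia}. Quasi-projective manifolds with negative holomorphic sectional curvature. \emph{Duke Math. J.} \textbf{171} (2022), 417--442.

\bibitem[GHX26]{GHX26}
\textsc{B.~Guo, L.~Hou and S.-Y.~Xie}. Entire curves on surfaces of log general type. arXiv:2612.24584.

\bibitem[KU76]{KU76}
\textsc{W.~Kaup and H.~Upmeier}. Banach spaces with biholomorphically equivalent unit balls are isomorphic. \emph{Proc. Amer. Math. Soc.} \textbf{58} (1976), 129--133.

\bibitem[KN63]{KN63}
\textsc{S.~Kobayashi and K.~Nomizu}. \emph{Foundations of differential geometry, I}. Interscience, 1963.

\bibitem[Lan86]{Lan86}
\textsc{S.~Lang}. Hyperbolic and Diophantine analysis. \emph{Bull. Amer. Math. Soc.} \textbf{14} (1986), 159--205.

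\bibitem[Lem81]{Lem81}
\textsc{L.~Lempert}. La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule. \emph{Bull. Soc. Math. France} \textbf{109} (1981), 427--474.

\bibitem[MS12]{MS12}
\textsc{D.~McDuff and D.~Salamon}. \emph{$J$-holomorphic curves and symplectic topology}. Second edition, American Mathematical Society, 2012.

\bibitem[MY83]{MY83}
\textsc{N.~Mok and S.-T.~Yau}. Completeness of the K\"ahler--Einstein metric on bounded domains and the characterization of domains of holomorphy by curvature conditions. \emph{Proc. Sympos. Pure Math.} \textbf{39}, Part 1 (1983), 41--59.

\bibitem[Ope26]{Ope26}
\textsc{OpenAI}. Canonical ampleness of compact hyperbolic K\"ahler manifolds. Preprint, September 2026, \url{github.com/openai/math}.

\bibitem[QT26]{QT26}
\textsc{X.~Qin and Y.~Tian}. Hyperbolicity, canonical ampleness, and compact complex spaces of general type. arXiv:2611.41453.

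\bibitem[Roy80]{Roy80}
\textsc{H.~L.~Royden}. The Ahlfors--Schwarz lemma in several complex variables. \emph{Comment. Math. Helv.} \textbf{55} (1980), 547--558.

\bibitem[TY17]{TY17}
\textsc{V.~Tosatti and X.~Yang}. An extension of a theorem of Wu--Yau. \emph{J. Differential Geom.} \textbf{107} (2017), 573--579.

\bibitem[WY16]{WY16}
\textsc{D.~Wu and S.-T.~Yau}. Negative holomorphic curvature and positive canonical bundle. \emph{Invent. Math.} \textbf{204} (2016), 595--604.

\bibitem[Yan93]{Yan93}
\textsc{L.~Yang}. \emph{Value distribution theory}. Springer, 1993.

\bibitem[Yau78]{Yau78}
\textsc{S.-T.~Yau}. A general Schwarz lemma for K\"ahler manifolds. \emph{Amer. J. Math.} \textbf{100} (1978), 197--203.

\end{thebibliography}
\end{document}
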